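\documentclass[10pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\oK}{\overline{K}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}
\newtheorem{exam}[thm]{Example}

\begin{document}

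\title{Varieties with dense rational points\\ and without the weak Hilbert property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Corvaja and Zannier asked in 2017 whether a smooth projective variety over a number field has the weak Hilbert property (WHP) as soon as its rational points are Zariski dense. We show that the answer is negative over every number field, and we give an explicit fourfold over $\Qq$. We also disprove Petersen's fibration conjecture over every number field: there is a smooth projective variety without WHP, fibred over $\Pp^1$, such that the generic fibre and almost all rational fibres have WHP. The same construction shows that WHP is not a birational invariant of smooth varieties. The results extend to all finitely generated fields of characteristic zero. A key proposition produces a ramified double cover whose branch divisor lies above a prescribed closed subset of a base variety. We take a subset of an abelian surface that the rational points miss modulo almost every prime. The form of the question which allows a finite extension of the ground field is not decided here.
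\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Previous work}

By the theorem of Chevalley and Weil, the rational points of a projective variety over a number field lift to finitely many twists of any given \'etale Galois cover. Corvaja and Zannier \cite{CZ} deduced that \'etale covers obstruct the Hilbert property. They introduced the weak Hilbert property in order to express the expectation that there is no other obstruction.

\begin{defi}
Let $Y$ be a normal connected variety over a field $K$ of characteristic zero. A {\bf cover} of $Y$ is a finite surjective morphism $X\to Y$ with $X$ normal and connected. Consider subsets of $Y(K)$ contained in
$$C(K)\cup g_1(X_1(K))\cup\dots\cup g_k(X_k(K)),$$
where $C\neq Y$ is closed and the $g_j\colon X_j\to Y$ are covers. Such a subset is {\bf thin} if the $g_j$ can be taken of degree at least $2$, and {\bf strongly thin} if they can be taken ramified. The variety $Y$ has {\bf HP} if $Y(K)$ is not thin, and {\bf WHP} if $Y(K)$ is not strongly thin.
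\end{defi}

\begin{ques}[cf.\ {\cite[Question-Conjecture 2]{CZ}}, {\cite[\S1.4]{FJ}}]\label{ques:CZ}
Let $Y$ be a smooth projective connected variety over a number field $K$ such that $Y(K)$ is Zariski dense. Does $Y$ have WHP over $K$?
\end{ques}

The answer is positive for curves by Faltings' theorem, and for abelian varieties by the theorem of Corvaja, Demeio, Javanpeykar, Lombardo and Zannier \cite{CDJLZ}. Further positive cases are collected in the survey \cite{FJ}. Smoothness cannot be weakened to normality, because of a singular example in \cite{CZ} (cf.\ \cite[\S1.4]{FJ}). Corvaja and Zannier allowed for the possibility that $K$ has to be replaced by a finite extension. We call the resulting weaker statement the {\em potential form} of the question (cf.\ \cite[Conjecture 1.2]{Pet}).

Two recent papers point towards a negative answer. Corvaja and Zannier \cite{CZ2} found a simply connected affine surface whose points over $\Zz$ are dense and thin. This settles an analogue of the question for integral points. Kozachinskiy, Pasten and Vidaux \cite{KPV} observed that WHP would fail for some variety with dense rational points if $\Zz$ were Diophantine in $\Qq$. To our knowledge no unconditional counterexample to Question \ref{ques:CZ} was known.

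Positive results on WHP are usually obtained by fibration arguments. Petersen formulated the general principle as follows.

\begin{conj}[{\cite[Conjecture 1.3]{Pet}}]\label{conj:fib}
Let $K$ be a finitely generated field of characteristic zero and $h\colon Y\to T$ a surjective morphism of smooth connected $K$-varieties, where $T$ has WHP. Then each of the following conditions implies that $Y$ has WHP.
\begin{enumerate}
\item[(a)] The points $c\in T(K)$ for which $Y_c$ has WHP form a set that is not strongly thin.
\item[(b)] The generic fibre of $h$ has WHP over the function field $R(T)$.
\end{enumerate}
\end{conj}

Part (a) is known when the fibres have HP rather than WHP. This is the mixed fibration theorem of Javanpeykar \cite{Jav} and Luger \cite{Lug}, which extends a theorem of Bary-Soroker, Fehm and Petersen \cite{BFP}. Products of smooth proper varieties are treated in \cite{CDJLZ}. Petersen proved (b) when $T$ has HP and $h$ is smooth and proper \cite[Theorem 1.6]{Pet}. He conjectured that it suffices for the generic fibre to be smooth and proper \cite[Conjecture 1.8]{Pet}.

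\subsection{Main results}

Our first theorem answers Question \ref{ques:CZ}.

\begin{thm}\label{thm:1}
Let $K$ be a finitely generated field of characteristic zero, for instance a number field. There is a smooth projective geometrically connected fourfold $Y$ over $K$ such that $Y(K)$ is Zariski dense and $Y$ does not have WHP over $K$.

More precisely, $Y$ has a ramified double cover such that every $K$-point of a dense open subset of $Y$ lifts to one of finitely many quadratic twists of that cover.
\end{thm}

Thus the conclusion of the Chevalley--Weil theorem can hold for a ramified cover of a smooth projective variety with dense rational points. Over $\Qq$ the equations are short.

\begin{exam}\label{exam:Q}
In the variables $x_1,y_1,x_2,y_2,t,\xi,\eta$, with $t\neq 0$, consider the system
\begin{gather*}
y_1^2=x_1^3-2,\qquad y_2^2=x_2^3-2,\\
\Big((x_1^2+x_1x_2+x_2^2)^2+y_1^2\,(t+t^{-1})\Big)\big(1-t\xi^2-t\eta^2+2t^2\xi^2\eta^2\big)+t\xi\eta=0 .
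\end{gather*}
It defines a fourfold $Y^\circ$, once a proper closed subset is removed as in Section \ref{sec:constr}. The set $Y^\circ(\Qq)$ is Zariski dense. At each of its points $t$ is a square multiplied by $\pm1$ or $\pm 2$. Nevertheless, extracting $\sqrt t$ defines a ramified cover of every smooth projective model of $Y^\circ$.
\end{exam}

Our second theorem disproves both parts of Conjecture \ref{conj:fib}, and also \cite[Conjecture 1.8]{Pet}, over every finitely generated field of characteristic zero.

\begin{thm}\label{thm:2}
Let $K$ be a finitely generated field of characteristic zero. There are a smooth projective geometrically connected sixfold $Y$ over $K$ and a surjective morphism $h\colon Y\to\Pp^1$ with the following properties.
\begin{enumerate}
\item[(a)] The generic fibre of $h$ has WHP over $R(\Pp^1)$.
\item[(b)] The fibre $Y_c$ has WHP over $K$ for all but finitely many $c\in\Pp^1(K)$.
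\item[(c)] The set $Y(K)$ is Zariski dense, and $Y$ does not have WHP over $K$.
\end{enumerate}
\end{thm}

In particular, smoothness of the morphism cannot be omitted from \cite[Theorem 1.6]{Pet}, even for $K=\Qq$ and base $\Pp^1$.

WHP is a birational invariant of smooth proper varieties \cite[Proposition 3.1]{CDJLZ}. It is recorded in \cite[\S1.4]{FJ} as unknown whether properness is needed for this. It is needed.

\begin{coro}\label{coro:bir}
The variety $Y$ of Theorem \ref{thm:2} can be chosen so that
\begin{enumerate}
\item[(a)] a dense open subscheme of $Y$ has WHP, and
\item[(b)] some smooth projective variety with WHP admits a generically finite morphism of degree $2$ onto $Y$.
\end{enumerate}
\end{coro}

\begin{rema}
For $K=\Qq$ the only arithmetic input to Example \ref{exam:Q} is the Mordell--Weil group of $y^2=x^3-2$ and the uniform bound on torsion. For a general number field we use the existence of elliptic curves of rank one, due to Koymans--Pagano \cite{KP} and Zywina \cite{Zyw}.

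No finite Galois extension of $K$ chosen in advance repairs the failure in Theorem \ref{thm:1} (cf.\ Proposition \ref{prop:L}). We do not, however, disprove the potential form of Question \ref{ques:CZ}, where the extension may depend on $Y$.
\end{rema}

\subsection{Strategy and outline of the paper}

Say that $W(K)$ {\em avoids} a closed subset $Z$ of a projective variety $W$ if, outside a fixed finite set of primes, no rational point of $W$ reduces into $Z$ (cf.\ Definition \ref{defi:avoid}). If $E$ is an elliptic curve with $E(K)\cong\Zz$, then $E(K)$ has cyclic image modulo every prime. So the dense set $(E\times E)(K)$ avoids the finite set $Z$ of all bases of $E[2]$.

A cover of $E\times E$ cannot be branched along a finite set. But a cover of a variety lying over $E\times E$ can be branched along a divisor that is contracted into $Z$. The rational points never meet such a divisor, so the Chevalley--Weil argument applies. The difficulty is to construct such a cover while keeping the rational points dense. This is done by the following proposition.

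\begin{prop}\label{prop:key}
Let $K$ be a finitely generated field of characteristic zero and $W$ a smooth projective geometrically connected $K$-variety with $W(K)$ Zariski dense. Let $Z\neq W$ be a non-empty closed subset and $n\in\{2,3\}$. There are a smooth projective geometrically connected $K$-variety $Y$ of dimension $\dim W+n$, a surjective morphism $f\colon Y\to W$ and a double cover $g\colon X\to Y$ such that the following hold.
\begin{enumerate}
\item[(a)] The set $Y(K)$ is Zariski dense.
\item[(b)] The cover $g$ is ramified, and it is \'etale over $Y\setminus f^{-1}(Z)$.
\item[(c)] If $W(K)$ avoids $Z$, then all $K$-points of a dense open subset of $Y$ lift to finitely many quadratic twists of $g$. In particular $Y$ does not have WHP.
\end{enumerate}
\end{prop}

We start from a pencil, with parameter $\lambda$, of genus one curves ($n=2$) or of K3 surfaces ($n=3$). The pencil carries an involution that acts freely for every finite value of $\lambda$. We twist it by $\sqrt t$, where $t$ is a new variable. At a point of the twisted family, $t$ can have odd valuation only if $\lambda$ has a pole. We then substitute for $\lambda$ a rational function on $W\times\Pp^1_t$ that has a pole at a valuation of this kind only above $Z$. Applied to the divisors of $Y$, this gives the second half of (b). Applied to the primes of $K$, it gives (c). The K3 surfaces have HP, and this provides WHP for the fibres in Theorem \ref{thm:2}.

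Several ingredients have precedents. Double fibres were used to confine rational points by Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{CSS}. Fibring over a base with restricted rational points is the idea behind Poonen's example \cite{Poo}; see \cite{BN} for bases of positive rank. The arithmetic of punctured products of abelian varieties is studied in \cite{CLX} and \cite{Lia}. Our proof of HP for the K3 surfaces is the argument of Corvaja--Zannier \cite{CZ} and Demeio \cite{Dem}.

Section \ref{sec:prel} contains preliminaries, and Section \ref{sec:pencils} studies the two pencils. Proposition \ref{prop:key} is proved in Section \ref{sec:constr}, and the fibres are examined in Section \ref{sec:fibres}. Sections \ref{sec:thm1} and \ref{sec:thm2} contain the proofs of the main theorems. Section \ref{sec:open} gives a complement and describes what is left open.

\section*{Notation}

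All ground fields have characteristic zero. A {\bf variety} is a separated scheme of finite type over a field. We write $R(Y)$ for the function field of an integral scheme $Y$, and $Y_c$ for the fibre over a point $c$. {\bf Dense} means Zariski dense. A discrete valuation has value group $\Zz$, and $v(0)=+\infty$. We use freely that HP is a birational invariant of normal connected varieties.

\section{Preliminaries}\label{sec:prel}

\subsection{Preliminaries on finitely generated fields}

\begin{fact}\label{fact:fg}
Let $F$ be a finitely generated field.
\begin{enumerate}
\item[(a)] The line $\Pp^1_F$ has HP (Hilbert). The $F$-points of an abelian variety form a finitely generated group (Mordell--Weil, Lang--N\'eron). A smooth projective curve of genus at least $2$ has finitely many $F$-points \cite{Fal}.
\item[(b)] An abelian variety $A$ over $F$ with $A(F)$ dense has WHP \cite[Theorem 1.3]{CDJLZ}.
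\item[(c)] If $F$ is a number field, then infinitely many pairwise non-isomorphic elliptic curves over $F$ have rank one (cf.\ \cite[Corollary 1.1]{KP}, \cite[Theorem 1.1]{Zyw}).
\end{enumerate}
\end{fact}

The next three lemmas are standard consequences of known results.

\begin{lemm}\label{lemm:tors}
For every finitely generated field $F$ there is an integer $N(F)\ge1$ that annihilates $E(F)_{\rm tors}$ for all elliptic curves $E$ over $F$.
\end{lemm}

\begin{proof}
Write $F=R(T)$, where $T$ is finite \'etale, of degree $\delta$ say, over a dense open subscheme of an affine space over $\Qq$. An elliptic curve over $F$ with a point of order $k$ spreads out over a dense open subscheme $T'$ of $T$, and the point has order $k$ in every fibre. The scheme $T'$ has a closed point of degree at most $\delta$ over $\Qq$. By Merel's theorem \cite{Mer}, $k$ is bounded in terms of $\delta$.
\end{proof}

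\begin{lemm}\label{lemm:rank1}
Over every finitely generated field $K$ there is an elliptic curve of rank one.
\end{lemm}

\begin{proof}
Write $K=R(T)$ with $T$ smooth, projective and geometrically connected over a number field $k$. The elliptic quotients of the Albanese variety of $T$ lie in finitely many $k$-isogeny classes. By Shafarevich's theorem they therefore lie in finitely many $k$-isomorphism classes. By Fact \ref{fact:fg}(c) some $E/k$ of rank one is not among them. Every morphism $T\to E$ is then constant, so $E(K)=E(k)$.
\end{proof}

A {\bf model} of a finitely generated field $K$ is a regular integral separated scheme $S$ of finite type over $\Zz[1/2]$ with $R(S)=K$. Each codimension $1$ point $s$ of $S$ defines a discrete valuation $v_s$ of $K$.

\begin{lemm}\label{lemm:squares}
Let $S$ be a model of $K$. The elements $d\in K^\times$ such that $v_s(d)$ is even for all codimension $1$ points $s$ lie in finitely many square classes.
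\end{lemm}

\begin{proof}
For such $d$, the normalization of $S$ in $K(\sqrt d)$ is \'etale over $S$ by purity of the branch locus. The group $\pi_1(S)$ has only finitely many open subgroups of index $2$ \cite{HH}.
\end{proof}

\subsection{Preliminaries on WHP}

\begin{lemm}\label{lemm:etale}
Let $X\to Y$ be an \'etale cover of normal connected $K$-varieties. If $X$ has WHP, then so has $Y$.
\end{lemm}

\begin{proof}
Let $Y'\to Y$ be a ramified cover and $X'$ a connected component of $X\times_Y Y'$. Then $X'\to Y'$ is an \'etale cover. If $X'\to X$ were \'etale, then $X'\to Y$ and hence $Y'\to Y$ would be \'etale. So $X'\to X$ is a ramified cover. It follows that the preimage in $X(K)$ of a strongly thin subset of $Y(K)$ is strongly thin.
\end{proof}

The following is a case of the mixed fibration theorem (cf.\ \cite{Jav}, \cite{Lug}). We include a proof because we need it for normal varieties.

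\begin{lemm}\label{lemm:mixed}
Let $p\colon Y\to B$ be a dominant morphism of normal connected $K$-varieties whose generic fibre is geometrically integral. Suppose that $B$ has WHP and that $Y_c$ has HP for all $K$-points $c$ of a dense open subset of $B$. Then $Y$ has WHP.
\end{lemm}

\begin{proof}
Let $g\colon X\to Y$ be a ramified cover. Let $B'$ be the normalization of $B$ in the algebraic closure of $R(B)$ in $R(X)$. Then $p\circ g$ factors through $B'$, and $X\to B'$ has geometrically integral generic fibre. Let $e$ be the degree of $R(X)$ over its subfield $R(Y)\otimes_{R(B)}R(B')$.

Suppose $e=1$. If $B'\to B$ were \'etale, then $Y\times_BB'$ would be an \'etale cover of $Y$ with function field $R(X)$, hence equal to $X$. So $B'\to B$ is ramified, and $p(g(X(K)))$ is strongly thin in $B$.

Suppose $e\geq 2$. For $c\in B(K)$ in a suitable dense open subset and $c'\in B'(K)$ above $c$, the morphism $X_{c'}\to Y_c$ is a cover of degree $e$. Every $K$-point of $X_c$ lies above such a $c'$. So $g(X_c(K))$ is thin in $Y_c$.

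Now let finitely many ramified covers of $Y$ and a dense open $V\subset Y$ be given. Choose $c\in B(K)$ outside the strongly thin sets that come from the covers with $e=1$. We can also require that $c$ lies in the finitely many open subsets above and that $V_c\neq\emptyset$. As $Y_c$ has HP, some point of $V_c(K)$ lifts to none of the covers.
\end{proof}

\subsection{Preliminaries on avoided subsets}

\begin{defi}\label{defi:avoid}
Let $K$ be finitely generated, $W$ a projective $K$-variety and $Z\subset W$ a closed subset. We say that $W(K)$ {\bf avoids} $Z$ if there are a model $S$ of $K$, a projective $S$-scheme $\WW$ with generic fibre $W$, and a closed subset $\ZZ\subset\WW$ with generic fibre $Z$, with the following property. For every $w\in W(K)$ and every codimension $1$ point $s\in S$, the extension $\Spec(\OO_{S,s})\to\WW$ of $w$ does not meet $\ZZ$.
\end{defi}

In the terminology of \cite{Pet}, all rational points of $W$ are near integral points of $\WW\setminus\ZZ$.

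\begin{rema}\label{rema:avoid}
The condition persists when $S$ is shrunk. By spreading out, avoided subsets are therefore stable under finite unions and under passage to closed subsets. For the same reason, if $\varphi\colon W'\to W$ is a morphism of projective varieties and $W(K)$ avoids $Z$, then $W'(K)$ avoids $\varphi^{-1}(Z)$.
\end{rema}

\begin{prop}\label{prop:avoid}
Let $E$ be an elliptic curve of rank one over a finitely generated field $K$, and let $\ell$ be a prime that does not divide the order of $E(K)_{\rm tors}$. Let $Z_E\subset E\times E$ be the finite closed subset whose geometric points are the bases of $E[\ell]$. Then $(E\times E)(K)$ is dense and avoids $Z_E$.
\end{prop}

\begin{proof}
Density holds because $E(K)$ is infinite. Choose a model $S$ on which $\ell$ is invertible and over which $E$ extends to an elliptic scheme $\EE$. The bases form an open and closed subscheme $\ZZ$ of the finite \'etale $S$-scheme $\EE[\ell]\times_S\EE[\ell]$.

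Let $s\in S$ have codimension $1$, and let $G$ be the image of the reduction homomorphism $E(K)\to\EE(k(s))$. Since $E(K)\otimes\Zz_{(\ell)}\cong\Zz_{(\ell)}$, the $\Zz_{(\ell)}$-module $G\otimes\Zz_{(\ell)}$ is cyclic. Hence $G[\ell]$ is cyclic, and $G$ contains no basis of $\EE_s[\ell]$.
\end{proof}

\section{Two pencils}\label{sec:pencils}

Define
$$P_\lambda=1-x^2-y^2+2x^2y^2+\lambda xy,\qquad Q=1+x^2-y^2+x^2y^2,$$
and
$$\Phi_2(\lambda;x,y)=P_\lambda,\qquad \Phi_3(\lambda;x,y,z)=P_\lambda+z^2Q.$$
For $n\in\{2,3\}$ let $V_{n,\lambda}\subset(\Pp^1)^n$ be the hypersurface of multidegree $(2,\dots,2)$ given by $\Phi_n=0$. All monomials in $\Phi_n$ have even total degree. So changing the sign of all coordinates is an involution of $V_{n,\lambda}$. The first lemma expresses that this involution acts freely whenever $\lambda$ is integral.

\begin{lemm}\label{lemm:corner}
Let $F$ be a field with a valuation $v\colon F^\times\to\Qq$ such that $v(2)=0$. Let $\lambda,u_1,\dots,u_n\in F$ satisfy $v(\lambda)\ge0$ and $v(u_i)\neq0$ for all $i$. Then $\Phi_n(\lambda;u_1,\dots,u_n)\neq0$.
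\end{lemm}

\begin{proof}
Put $e_i=2$ if $v(u_i)<0$ and $e_i=0$ if $v(u_i)>0$. Among the monomials in the $u_i$ with exponents in $\{0,1,2\}$, the monomial $\prod u_i^{e_i}$ is the only one of minimal valuation. Its coefficient in $\Phi_n$ is $1$, $-1$ or $2$, hence a unit. All other coefficients are integral.
\end{proof}

\begin{lemm}\label{lemm:geom}
There is a finite closed subset $\Lambda\subset\Aa^1_\Qq$ containing $0$ such that the following hold for every $\lambda\notin\Lambda$, over any field of characteristic zero.
\begin{enumerate}
\item[(a)] $V_{2,\lambda}$ is a smooth geometrically connected curve of genus one.
\item[(b)] $V_{3,\lambda}$ is a smooth K3 surface.
\item[(c)] The projection $(y,z)\colon V_{3,\lambda}\to\Pp^1\times\Pp^1$ is finite.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) The curve $P_\lambda=0$ meets the four lines $x=0$, $y=0$, $x=\infty$, $y=\infty$ in the zeros of
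$$1-y^2,\qquad 1-x^2,\qquad 2y^2-1,\qquad 2x^2-1$$
respectively. These eight points are the base points of the pencil. The intersections are transversal, so each member with $\lambda\neq\infty$ is smooth at the base points. By Bertini's theorem almost all members are smooth.

(b) The curve $\Gamma$ given by $Q=(1+x^2)+y^2(x^2-1)=0$ is smooth, because $1+x^2$ and $x^2-1$ are coprime and separable. Of the eight base points it contains exactly $(0,\pm1)$. At these two points
$$dP_\lambda=\pm(\lambda\,dx-2\,dy),\qquad dQ=\mp2\,dy,$$
so the two curves are transversal there if $\lambda\ne0$. Bertini's theorem, applied on $\Gamma$, now shows that $V_{2,\lambda}$ and $\Gamma$ are transversal everywhere for almost all $\lambda$.

In homogeneous coordinates $(z_0:z_1)$ the surface is $z_0^2P_\lambda+z_1^2Q=0$. At a singular point we have $z_0P_\lambda=z_1Q=0$ and $z_0^2\,dP_\lambda+z_1^2\,dQ=0$. For $z_0z_1\neq0$ this contradicts transversality. For $z_0z_1=0$ it contradicts the smoothness of $V_{2,\lambda}$ or of $\Gamma$. A smooth surface of multidegree $(2,2,2)$ is a K3 surface.

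(c) The coefficients of $1$, $x$ and $x^2$ in $\Phi_3$ are
$$(1-y^2)(1+z^2),\qquad \lambda y,\qquad (2y^2-1)+z^2(1+y^2).$$
We view them as forms of bidegree $(2,2)$ and show that they have no common zero. As $\lambda\neq0$, the second vanishes only for $y=0$, $y=\infty$ or $z=\infty$. On these three lines the other two coefficients restrict to the pairs
$$(1+z^2,\ z^2-1),\qquad(-1-z^2,\ 2+z^2),\qquad(1-y^2,\ 1+y^2).$$
None of these pairs has a common zero on $\Pp^1$.
\end{proof}

\begin{lemm}\label{lemm:points}
Let $F$ be a finitely generated field. For all but finitely many $\lambda\in F$ the following hold.
\begin{enumerate}
\item[(a)] The set $V_{2,\lambda}(F)$ is infinite.
\item[(b)] All but finitely many fibres of $z\colon V_{3,\lambda}\to\Pp^1$ over $F$-points have infinitely many $F$-points. In particular $V_{3,\lambda}(F)$ is dense.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $N=N(F)$ be as in Lemma \ref{lemm:tors}. For a smooth curve $D\subset\Pp^1\times\Pp^1$ of bidegree $(2,2)$, let $\delta_D$ be the class of $\OO(1,-1)|_D$ in the Jacobian of $D$. If $D$ is defined over $F$, has an $F$-point, and satisfies $N\delta_D\ne0$, then $D(F)$ is infinite.

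(a) Consider the birational involutions
$$\iota_1(x,y)=\Big(x,\ \frac{1-x^2}{(2x^2-1)\,y}\Big),\qquad \iota_2(x,y)=\Big(\frac{1-y^2}{(2y^2-1)\,x},\ y\Big)$$
of $\Pp^1\times\Pp^1$. On a smooth member $D=V_{2,\lambda}$ they induce the deck transformations of the projections $x$ and $y$. So $\varphi=\iota_2\circ\iota_1$ induces the translation by $-\delta_D$ on $D$. (This is a QRT map in the sense of \cite{QRT}.) At the generic points of the lines $x=0$ and $x=\infty$ we compute
$$\varphi(0,y)=(\infty,-1/y),\qquad\varphi(\infty,y)=(0,-1/(2y)).$$
Thus $\varphi^2(0,y)=(0,y/2)$, and $\varphi$ has infinite order. Hence $\varphi^N$ induces the identity on only finitely many members of the pencil. For all other smooth members $N\delta_D\neq0$. Every member contains the point $(0,1)$, so (a) follows.

(b) Let $\lambda\notin\Lambda$ be such that $N\delta_D\neq0$ for $D=V_{2,\lambda}$. The fibres $D_z$ of $z$ are curves of bidegree $(2,2)$ through $(0,1)$, and $D_0=D$. Over the open set where $D_z$ is smooth, $z\mapsto N\delta_{D_z}$ is a section of the Jacobian fibration. It does not vanish at $z=0$, so it has only finitely many zeros.
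\end{proof}

The next proposition is an instance of Demeio's criterion for surfaces with several genus one fibrations (cf.\ \cite[Theorem 1.1]{Dem}, and \cite[Theorem 6.1]{GM} for finitely generated fields). We recall the argument, which goes back to \cite{CZ}.

\begin{prop}\label{prop:HP}
Let $F$ be a finitely generated field. Then $V_{3,\lambda}$ has HP over $F$ for all but finitely many $\lambda\in F$.
\end{prop}

\begin{proof}
Let $\lambda\notin\Lambda$ be as in Lemma \ref{lemm:points}(b), and put $V=V_{3,\lambda}$. The coordinates $y$ and $z$ define two genus one fibrations of $V$. Suppose that
$$V(F)\subset C(F)\cup\bigcup_{j\in J}g_j(X_j(F))$$
with $C\neq V$ closed and finitely many covers $g_j$ of degree at least $2$. We may assume that each $X_j$ has an $F$-point, and hence is geometrically connected. As $V$ is geometrically simply connected, each $g_j$ has a non-empty branch curve. Let $J'$ be the set of those $j$ whose branch curve lies in fibres of $z$. By Lemma \ref{lemm:geom}(c), the branch curve of $g_j$ dominates the $y$-line if $j\in J'$. It dominates the $z$-line if $j\notin J'$.

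Suppose the branch curve of $g_j$ dominates the base of one of the two fibrations. The preimage in $X_j$ of the generic fibre is a connected smooth curve, ramified over a curve of genus one. Its geometric components are conjugate, so they all have genus at least $2$. The same then holds over almost all closed fibres $D$. By Faltings' theorem $g_j(X_j(F))\cap D$ is finite for these $D$. $(*)$

Let $D$ be a fibre of $z$ over an $F$-point, outside a suitable finite set of fibres. Then $D$ is an elliptic curve with origin $(0,1)$, and $D(F)$ is infinite. For $j\in J'$ the cover $g_j$ is \'etale over $D$. So $g_j(X_j(F))\cap D$ is a finite union of cosets of subgroups of finite index in $D(F)$. The complement in $D(F)$ of the union of these sets over $j\in J'$ is again a union of such cosets. By $(*)$ this complement is finite, so it is empty. We conclude that, outside finitely many fibres of $z$, every point of $V(F)$ lifts to some $X_j$ with $j\in J'$. $(**)$

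On a smooth fibre $D'$ of $y$ let $H$ be the degree $2$ class of a fibre of $z|_{D'}$. The points $p\in D'$ with $N(F)(2p-H)=0$ are finite in number. As $D'$ varies they lie in a proper closed subset of $V$. Since $V(F)$ is dense, infinitely many fibres $D'$ contain an $F$-point outside this subset, and for these $D'(F)$ is infinite. Choose such a $D'$ for which $(*)$ holds for all $j\in J'$. Then only finitely many points of $D'(F)$ lift to the $X_j$ with $j\in J'$. This contradicts $(**)$.
\end{proof}

\section{Double covers branched above a prescribed subset}\label{sec:constr}

\begin{setup}\label{setup}
Let $K$ be a field of characteristic zero, $W$ a smooth projective geometrically connected $K$-variety and $n\in\{2,3\}$. Let $a_1,\dots,a_r\in R(W)^\times$, with $r\geq2$. Assume that there is a point of $W(\oK)$ at which all $a_k$ are regular and vanish. Fix a power $m$ of $2$ with $m\ge r$, and put
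$$b=\sum_{k=1}^r a_k^m\,(t+t^{-1})^{k-1},\qquad \lambda=1/b .$$
Let $W^\circ\subset W$ be a dense open subscheme on which all $a_k$ are regular and invertible. Let $B\subset W^\circ\times\Gm$ be the open subscheme of all $(w,t)$ with $b\neq0$ and $\lambda\notin\Lambda$.
\end{setup}

For every $w\in W^\circ$ the function $t\mapsto b(w,t)$ is non-constant, because $r\geq 2$ and $a_r(w)\neq0$. In particular $B\to W^\circ$ is surjective.

The polynomial $\Phi_n(\lambda;\tau\xi_1,\dots,\tau\xi_n)$ is even in $\tau$. We write it as $\Psi_n(\lambda,t;\xi_1,\dots,\xi_n)$ with $t=\tau^2$. For example
$$\Psi_2(\lambda,t;\xi,\eta)=1-t\xi^2-t\eta^2+2t^2\xi^2\eta^2+\lambda t\xi\eta .$$
Let $Y^\circ\subset B\times\Aa^n$ be the hypersurface $\Psi_n=0$. Let $\tilde B\to B$ and $X^\circ\to Y^\circ$ be the finite \'etale morphisms given by $\tau^2=t$. Then $\tilde B$ is an open subscheme of $W^\circ\times\Gm$ with coordinates $(w,\tau)$. Using $\tau\xi_1,\dots,\tau\xi_n$ as coordinates, we see that
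\begin{equation}\label{eq:fibre}
\text{the fibre of $X^\circ\to\tilde B$ over $(w,\tau)$ is $V_{n,\lambda}\cap\Aa^n$, where $\lambda=\lambda(w,\tau^2)$.}
\end{equation}
By Lemma \ref{lemm:geom}, the morphisms $X^\circ\to\tilde B$ and $Y^\circ\to B$ are smooth with geometrically integral fibres. So $X^\circ$ and $Y^\circ$ are smooth and geometrically integral of dimension $\dim W+n$. In particular $t$ is not a square in $R(Y^\circ_{\oK})$.

By resolution of singularities we can choose a smooth projective variety $Y$ that contains $Y^\circ$ as a dense open subscheme and on which $Y^\circ\to B$ extends to a morphism $Y\to W\times\Pp^1$. Let $f\colon Y\to W$ be its first component. For $d\in K^\times$ let
$$g_d\colon X_d\to Y$$
be the normalization of $Y$ in $R(Y)(\sqrt{t/d})$. These double covers are the quadratic twists of $g:=g_1\colon X\to Y$. We have $g^{-1}(Y^\circ)=X^\circ$. A point $p\in Y^\circ(K)$ lifts to $X_d(K)$ if and only if $t(p)/d$ is a square.

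The local rings of $Y$ are factorial. Hence the branch locus of $g_d$ is the union of the prime divisors of $Y$ along which $t$ has odd order.

\begin{lemm}\label{lemm:odd}
Let $F$ be an extension field of $K$ and $v$ a discrete valuation of $F$ with $v(2)=0$, not necessarily trivial on $K$. Let $(w,t,\xi_1,\dots,\xi_n)\in Y^\circ(F)$. If $v(t)$ is odd, then $v(a_k(w))>0$ for all $k$.
\end{lemm}

\begin{proof}
We have $v(t+t^{-1})=-|v(t)|$, which is negative and odd. The summands of $b$ have valuations
$$m\,v(a_k(w))-(k-1)|v(t)|,\qquad k=1,\dots,r.$$
These are pairwise incongruent modulo $m$, since $m$ is a power of $2$ and $m\geq r$. So $v(b)$ is their minimum.

Suppose that $v(a_k(w))\le0$ for some $k$. Then $v(b)\leq0$, that is, $v(\lambda)\geq0$. Extend $v$ to $F(\tau)$, where $\tau^2=t$. Each $v(\tau\xi_i)$ lies in $\frac12+\Zz$ or equals $+\infty$, and so is non-zero. Lemma \ref{lemm:corner} gives $\Phi_n(\lambda;\tau\xi_1,\dots,\tau\xi_n)\neq0$. This contradicts the equation of $Y^\circ$.
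\end{proof}

\begin{lemm}\label{lemm:ram}
The cover $g_d$ is ramified for every $d\in K^\times$. The same holds with $Y$ replaced by any smooth projective variety birational to it.
\end{lemm}

\begin{proof}
We first construct a point of $Y^\circ$ over $\oK((\epsilon))$ with $t=\epsilon$. Choose a smooth germ of a curve in $W_{\oK}$ that passes through a common zero of the $a_k$ and meets $W^\circ$. After the substitution $\epsilon\mapsto\epsilon^r$ it gives a point $w\in W^\circ(\oK((\epsilon)))$ with $\ord\,a_k(w)\ge r$ for all $k$. Put $t=\epsilon$. As in the previous proof $b\neq0$, and
$$\ord\,b\ge mr-(r-1)\geq1.$$
So $\lambda$ has a pole. In particular $\lambda\notin\Lambda$, and $(w,t)$ is a point of $B$.

Put $\xi_2=1$, and $\xi_3=0$ if $n=3$. After multiplication by $b/t$ the equation $\Psi_n=0$ reads
$$(b/t)(1-t)+\xi_1+b\,(2t-1)\,\xi_1^2=0 .$$
Its coefficients lie in $\oK[[\epsilon]]$, and modulo $\epsilon$ it is monic and linear in $\xi_1$. By Hensel's lemma it has a solution. This gives the required point $p$.

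Suppose that $t$ has even order along every prime divisor of $Y$. The point $p$ extends to $\Spec(\oK[[\epsilon]])\to Y$. Near the image of the closed point we can write $t=\alpha\beta^2$, where $\alpha$ is a unit and $\beta$ is a rational function that is regular and invertible on the part of this neighbourhood inside $Y^\circ$. Then $\ord\,t(p)$ is even, a contradiction. So $t$ has odd order along some prime divisor $D$ of $Y$, and $g_d$ is ramified.

Finally let $Y'$ be smooth, projective and birational to $Y$. If $t$ had even order along all prime divisors of $Y'$, it would be a unit times a square at the centre on $Y'$ of the valuation $v_D$. Then $v_D(t)$ would be even.
\end{proof}

\begin{lemm}\label{lemm:dense}
If $K$ is finitely generated and $W(K)$ is dense, then $Y(K)$ is dense.
\end{lemm}

\begin{proof}
The function $\lambda$ is non-constant on $\tilde B$. So the points of $\tilde B(K)$ at which $\lambda$ misses the finitely many exceptions of Lemma \ref{lemm:points} are dense. By \eqref{eq:fibre} the fibres of $X^\circ$ over these points have dense sets of $K$-points. Hence $X^\circ(K)$ is dense, and so is its image in $Y$.
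\end{proof}

\begin{defi}
Let $Z\subset W$ be closed. We call $a_1,\dots,a_r$ {\bf adapted to $Z$} if $a_k=\sigma_k/\sigma_0$, where $\sigma_0,\dots,\sigma_r$ are non-zero sections of a line bundle on $W$ and $Z$ is the set of common zeros of $\sigma_1,\dots,\sigma_r$.
\end{defi}

\begin{rema}\label{rema:adapted}
For every non-empty closed $Z\neq W$ there are functions as in Setup \ref{setup} that are adapted to $Z$. Take a very ample line bundle $L$ such that $\mathcal I_Z\otimes L$ is globally generated. Let $\sigma_1,\dots,\sigma_r$ be non-zero generating sections, repeating one of them if necessary to have $r\geq2$. Let $\sigma_0$ be a section of $L$ that does not vanish at some point of $Z$.
\end{rema}

\begin{prop}\label{prop:constr}
In Setup \ref{setup} assume that $a_1,\dots,a_r$ are adapted to $Z$.
\begin{enumerate}
\item[(a)] The cover $g$ is \'etale over $Y\setminus f^{-1}(Z)$.
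\item[(b)] If $K$ is finitely generated and $W(K)$ avoids $Z$, then there is a finite set $\Delta\subset K^\times$ with
$$Y^\circ(K)\subset\bigcup_{d\in\Delta}g_d(X_d(K)).$$
In particular $Y(K)$ is strongly thin.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $D$ be a prime divisor of $Y$ with $v_D(t)$ odd. Apply Lemma \ref{lemm:odd} to $F=R(Y)$, the valuation $v_D$ and the generic point of $Y^\circ$. We get $v_D(\sigma_k/\sigma_0)>0$ for $k=1,\dots,r$. So the sections $f^*\sigma_1,\dots,f^*\sigma_r$ vanish on $D$, and $f(D)\subset Z$.

(b) Let $S$, $\WW$ and $\ZZ$ be as in Definition \ref{defi:avoid}. After shrinking $S$, the line bundle and its sections $\sigma_0,\dots,\sigma_r$ extend to $\WW$, and $\ZZ$ is the set of common zeros of $\sigma_1,\dots,\sigma_r$. Let $p\in Y^\circ(K)$ and $w=f(p)$. Let $s$ be a codimension $1$ point of $S$.

If $v_s(t(p))$ were odd, then Lemma \ref{lemm:odd} would give $v_s(a_k(w))>0$ for all $k$. The sections $\sigma_k=a_k\sigma_0$ would then all vanish at the reduction of $w$ at $s$. This is impossible because $W(K)$ avoids $Z$. So $v_s(t(p))$ is even for every $s$. By Lemma \ref{lemm:squares} the values $t(p)$ lie in finitely many square classes, and we let $\Delta$ be a set of representatives. The last assertion follows from Lemma \ref{lemm:ram}.
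\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Choose functions adapted to $Z$ by Remark \ref{rema:adapted}. Then (a) is Lemma \ref{lemm:dense}. Part (b) is Lemma \ref{lemm:ram} together with Proposition \ref{prop:constr}(a). Part (c) is Proposition \ref{prop:constr}(b).
\end{proof}

\section{The fibres}\label{sec:fibres}

In this section we keep Setup \ref{setup}, with $n=3$ and $K$ finitely generated. The function $\tau$ is a morphism $X\to\Pp^1$, because $X$ is normal and $\tau^2=t$ is a morphism. So we have a morphism $(f\circ g,\tau)\colon X\to W\times\Pp^1$ that extends $X^\circ\to\tilde B$.

\begin{lemm}\label{lemm:up}
Let $F/K$ be a finitely generated extension and $W'$ a normal connected $F$-variety with WHP. Let $W'\to W$ be a $K$-morphism whose image meets $W^\circ$. Let $X'$ be a normal connected $F$-variety with a morphism to $W'\times\Pp^1$. If $X'$ is birational to $X^\circ\times_WW'$ over $W'\times\Pp^1$, then $X'$ has WHP over $F$.
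\end{lemm}

\begin{proof}
The variety $W'\times\Pp^1$ has WHP by Lemma \ref{lemm:mixed}, and $\lambda$ is a non-constant rational function on it. By \eqref{eq:fibre}, the generic fibre of $X'\to W'\times\Pp^1$ is geometrically integral. For the $F$-points of a dense open subset, the fibre is normal, connected and birational to $V_{3,\lambda}$. After shrinking this subset, $\lambda$ misses the finitely many exceptions of Proposition \ref{prop:HP}, so these fibres have HP. Apply Lemma \ref{lemm:mixed} again.
\end{proof}

\begin{prop}\label{prop:fibres}
Suppose that $W=A\times T$, where $A$ is an abelian variety with $A(K)$ dense. Suppose that $a_1,\dots,a_r$ are adapted to a closed subset $Z$ that does not dominate $T$. Let $h\colon Y\to T$ be the composite of $f$ with the projection.

Then there is a dense open $T_0\subset T$ with the following property. For every finitely generated extension $F/K$ and every $c\in T_0(F)$, the fibre $Y_c$ is smooth, projective and geometrically connected, and it has WHP over $F$.
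\end{prop}

\begin{proof}
Choose $T_0$ disjoint from the image of $Z$, such that $h$ is smooth over $T_0$ and $Y^\circ$ is dense in every fibre over $T_0$. Let $c\in T_0(F)$. The scheme $X^\circ_c$ is smooth with geometrically integral fibres over a non-empty open subset of $A_F\times\Gm$. So it is geometrically integral.

By Proposition \ref{prop:constr}(a) the morphism $X_c\to Y_c$ is finite \'etale. Hence $X_c$ is smooth and contains $X_c^\circ$ as a dense open subscheme. It follows that $X_c$ and $Y_c$ are geometrically connected.

The variety $W'=A_F\times\{c\}$ has WHP over $F$ by Fact \ref{fact:fg}(b). By Lemma \ref{lemm:up} the variety $X_c$ has WHP. By Lemma \ref{lemm:etale} so has $Y_c$.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:thm1}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By Lemma \ref{lemm:rank1} there is an elliptic curve $E$ of rank one over $K$. Let $Z_E\subset E\times E$ be as in Proposition \ref{prop:avoid}. Then $(E\times E)(K)$ is dense and avoids $Z_E$. Apply Proposition \ref{prop:key} with $W=E\times E$, $Z=Z_E$ and $n=2$.
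\end{proof}

\begin{proof}[Proof of the assertions in Example \ref{exam:Q}]
Let $E$ be the curve $y^2=x^3-2$. Its group of rational points is infinite cyclic, generated by $(3,5)$ (cf.\ \cite{Cas}). In Setup \ref{setup} take $W=E\times E$, $n=r=m=2$ and
$$a_1=x_1^2+x_1x_2+x_2^2,\qquad a_2=y_1 .$$
Both functions vanish at $((\sqrt[3]2,0),(\omega\sqrt[3]2,0))$, where $\omega$ is a primitive cube root of unity. The last equation of the example is $b\Psi_2=0$. Density follows from Lemma \ref{lemm:dense}, and the ramification of $\sqrt t$ from Lemma \ref{lemm:ram}.

It remains to show that $v_p(t)$ is even at every point of $Y^\circ(\Qq)$ and for every odd prime $p$. If not, then $v_p(a_1)>0$ and $v_p(y_1)>0$ by Lemma \ref{lemm:odd}. From $x_1^3=y_1^2+2$ we see that $x_1$ is $p$-integral. Then $x_2$ is $p$-integral too, because $a_1$ is monic in $x_2$. The identity $y_2^2-y_1^2=(x_2-x_1)a_1$ gives $v_p(y_2)>0$.

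For $p=3$ we obtain $x_1^3\equiv2\pmod 9$, which is impossible. For $p\geq5$ the curve $E$ has good reduction, and both points $(x_i,y_i)$ reduce to points of order $2$. The two reductions are distinct: otherwise $3x_1^2\equiv a_1\equiv0\pmod p$, whereas $x_1^3\equiv2\pmod p$. But the image of $E(\Qq)$ in $E(\mathbb F_p)$ is cyclic, so it has at most one element of order $2$.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:thm2}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $E$ and $Z_E$ be as in Section \ref{sec:thm1}, and put
$$A=E\times E,\qquad W=A\times\Pp^1,\qquad Z=Z_E\times\{0\}.$$
The set $W(K)$ is dense. It avoids $Z$ by Proposition \ref{prop:avoid} and Remark \ref{rema:avoid}. Carry out the construction of Section \ref{sec:constr} with $n=3$ and with functions adapted to $Z$. The resulting variety $Y$ has dimension $6$. Assertion (c) follows from Lemma \ref{lemm:dense} and Proposition \ref{prop:constr}(b).

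The subset $Z$ does not dominate $T=\Pp^1$, so Proposition \ref{prop:fibres} applies to $h\colon Y\to\Pp^1$. Taking $F=R(\Pp^1)$ and the generic point for $c$ gives (a). Taking $F=K$ gives (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:bir}]
We keep the notation of the last proof. The variety $W$ has WHP by Fact \ref{fact:fg}(b) and Lemma \ref{lemm:mixed}. Put $U=Y\setminus f^{-1}(Z)$. By Lemma \ref{lemm:up} with $W'=W$, the variety $g^{-1}(U)$ has WHP. It is an \'etale cover of $U$ by Proposition \ref{prop:constr}(a). So $U$ has WHP by Lemma \ref{lemm:etale}, which proves (a).

For (b) let $X'\to X$ be a projective resolution of singularities. Then $X'$ has WHP by Lemma \ref{lemm:up}, and $X'\to Y$ has degree $2$.
\end{proof}

\begin{rema}
One can also apply Proposition \ref{prop:fibres} with $A=0$, $T=E\times E$ and $Z=Z_E$. This gives a fivefold, fibred over an abelian surface, that violates both parts of Conjecture \ref{conj:fib}.
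\end{rema}

\section{Discussion of open problems}\label{sec:open}

In the potential form of Question \ref{ques:CZ}, the field extension has to depend on the variety.

\begin{prop}\label{prop:L}
Let $K$ be finitely generated and $L/K$ a finite Galois extension. There is a smooth projective geometrically connected $K$-variety $Y$ such that $Y(K)$ is dense and $Y_L$ does not have WHP over $L$.
\end{prop}

\begin{proof}
Let $E$ be an elliptic curve of rank one over $L$, and let $R$ be its Weil restriction to $K$. Let $A$ be the identity component of the Zariski closure of $R(K)=E(L)$ in $R$. Then $A(K)$ is dense in $A$. The canonical homomorphism $\varphi\colon A_L\to E$ has infinite image, so it is surjective.

Put $W=A\times A$. Choose a point of $W(\oK)$ that $\varphi\times\varphi$ maps into $Z_E$, and let $Z\subset W$ be the closed point below it. Then
$$Z_L\subset\bigcup_{\sigma\in\Gal(L/K)}(\varphi^\sigma\times\varphi^\sigma)^{-1}(Z_{E^\sigma}),$$
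where the same prime $\ell$ is used for all conjugates $E^\sigma$. Each group $E^\sigma(L)$ is isomorphic to $E(L)$. So $W(L)$ avoids $Z_L$ by Proposition \ref{prop:avoid} and Remark \ref{rema:avoid}.

Construct $Y$ over $K$ from functions adapted to $Z$. Then $Y(K)$ is dense by Lemma \ref{lemm:dense}. The construction commutes with extension of the ground field. So $Y(L)$ is strongly thin by Proposition \ref{prop:constr}(b).
\end{proof}

The method does not reach all finite extensions with a single variety. Once $Z$ acquires a rational point it is no longer avoided. On the other hand, we cannot prove that our varieties gain WHP over a larger field.

\begin{ques}
Let $Y$ be the fourfold of Example \ref{exam:Q}. Is there a number field $L$ such that the values of $t$ on $Y^\circ(L)$ meet infinitely many square classes of $L$?
\end{ques}

The potential form of Question \ref{ques:CZ} predicts that there is. A proof would have to produce rational points on infinitely many non-trivial twists of a family of genus one curves.

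Our examples also rely on a non-constant morphism to an abelian variety. They therefore give no information on simply connected varieties \cite[Question-Conjecture 1]{CZ}, which is the case relevant to the inverse Galois problem. Nor do they decide the conjecture on N\'eron models of elliptic curves in \cite[Section 10]{Pet}.

\end{document}
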